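\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumerate}
\usepackage[margin=2.3cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\lie}[1]{\mathfrak{#1}}
\DeclareMathOperator{\Pol}{Pol}
\def\ZZ{\mathbb Z}\def\RR{\mathbb R}\def\TT{\mathbb T}\def\FF{\mathbb F}\def\LL{\mathbb L}
\def\KK{\mathcal K}\def\ii{\mathbf i}\def\ee{\mathbf e}\def\vv{\mathbf v}
\def\xx{\mathbf x}\def\gv{\mathbf g}\def\BB{\mathbf B}

\begin{document}

\title[Cluster monomials in canonical bases]{A characterization of cluster monomials in canonical bases of quantum Schubert cells}
\author{Claude}
\date{Autonomous unpublished manuscript}

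\begin{abstract}
The canonical basis of a quantum Schubert cell contains all quantum cluster monomials. We determine which elements these are, in every symmetrizable type: they are the elements which, together with all their multiples, are minimal for the common dominance order of some finite set of seeds. In particular, the basis element attached to a Littlewood--Richardson coefficient equal to one is a cluster monomial. The proof rests on an extremal principle valid for all cluster algebras with a green-to-red sequence. The same principle gives a contractibility theorem for cluster complexes.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and main results}

Let $\lie g$ be a symmetrizable Kac--Moody algebra and let $w$ be an element of length $m$ of its Weyl group. Following Berenstein and Greenstein~\cite{BG}, denote by $U_q(w)\subset U_q(\lie n^+)$ the quantum Schubert cell and by $\BB(w)=\BB^{up}\cap U_q(w)$ its canonical basis. Each reduced word $\ii\in R(w)$ labels this basis as $\{b_{\ii,\mathbf a}:\mathbf a\in\ZZ_{\ge0}^m\}$.

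The bases computed in~\cite[\S5]{BG} consist of monomials in finitely many $q$-commuting families. This is explained by the fact that $U_q(w)$ is a quantum cluster algebra~\cite{GLS,GY} whose cluster monomials belong to $\BB(w)$~\cite{KKKO,Q1,Q2,McN}. In general they form a proper subset~\cite{Lec}. Since they are defined by a recursion, it is hard to recognize them without producing a sequence of mutations. This paper has two objectives:
\begin{itemize}
\item to characterize cluster monomials inside $\BB(w)$ by inequalities;
\item to deduce that basis elements singled out by representation theory are cluster monomials.
\end{itemize}

Let $\BB[w]\supset\BB(w)$ be the basis obtained by inverting the frozen variables. Cluster monomials may involve negative powers of these, and are normalized to be bar-invariant. Each seed $t$ has an extended exchange matrix $\tilde B_t$ and provides a bijection $\gv_t:\BB[w]\to\ZZ^m$, the $g$-vector (see \S\ref{ss:pf12}). The \emph{dominance order} of $t$ is defined by
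$$
b'\preceq_t b\iff \gv_t(b')-\gv_t(b)\text{ is a non-negative integer combination of columns of }\tilde B_t .
$$
For $N\ge1$ let $b^{[N]}\in\BB[w]$ be the element with $g$-vector $N\gv_t(b)$. It does not depend on $t$, and $b_{\ii,\mathbf a}^{[N]}=b_{\ii,N\mathbf a}$. Our first result produces cluster monomials below a given element.

\begin{theorem}\label{thm:exist}
For every finite set of seeds $\mathcal S$ there are an integer $N\ge1$ and a finite set of seeds $\mathcal S'$ with the following property. For each $b\in\BB[w]$ there is a cluster monomial $c$ of a seed from $\mathcal S'$ such that $c\preceq_t b^{[N]}$ for all $t\in\mathcal S$.
\end{theorem}

Call $b\in\BB[w]$ \emph{isolated} if there is a finite set of seeds $\mathcal S$ such that, for all $N\ge1$ and $b'\in\BB[w]$,
$$
b'\preceq_t b^{[N]}\ \text{ for all }t\in\mathcal S\quad\Longrightarrow\quad b'=b^{[N]}.
$$
The seeds in $\mathcal S$ need not be related to $b$ in any way.

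\begin{theorem}\label{thm:char}
An element of $\BB[w]$ is a cluster monomial if and only if it is isolated.
\end{theorem}

Theorems~\ref{thm:exist} and~\ref{thm:char} are proved in \S\ref{ss:pf12}.

\begin{remark}
\begin{enumerate}[\rm(a)]
\item Dominance in all seeds at once was studied by Qin~\cite{Q3}, and described in rank two by Rupel and Stella~\cite{RS}. The minimality of cluster monomials is essentially contained in~\cite{Q3}. The new part of Theorem~\ref{thm:char} is the converse.
\item Every basis element occurring in $b^N$ is $\preceq_t b^{[N]}$ for all $t$. So an isolated element is \emph{real}, that is, $b^2=b^{[2]}$. The reachability conjecture, which goes back to Hernandez and Leclerc~\cite{HL}, predicts that all real elements are cluster monomials. Sakamoto~\cite{Sak} proved it for symmetric $\lie g$ when the cluster algebra is acyclic. We do not prove that conjecture. Theorem~\ref{thm:char} places no restriction on $\lie g$ or $w$, but it assumes more about $b$. It reduces the conjecture to the assertion that real elements are isolated.
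\end{enumerate}
\end{remark}

For the second objective, let $\lie g$ be of finite type, so that $\BB^{up}=\BB(w_\circ)$. For $\ii\in R(w_\circ)$ put $\alpha_\ii^{(k)}=s_{i_1}\cdots s_{i_{k-1}}(\alpha_{i_k})$. The Mirkovi\'c--Vilonen polytope $\Pol(b)$ of $b\in\BB^{up}$ is the convex hull of the points
$$
\mu_{\ii,k}(b)=\sum_{l\le k}a_l\,\alpha_\ii^{(l)},\qquad \ii\in R(w_\circ),\quad 0\le k\le m,\quad\text{where } b=b_{\ii,\mathbf a}.
$$

\begin{theorem}\label{thm:MV}
Let $\lie g$ be of finite type. There are an integer $N=N(\lie g)\ge1$ and a finite set of seeds such that, for each $b\in\BB^{up}$, some cluster monomial $c\in\BB^{up}$ of one of these seeds satisfies
$$
\deg c=N\deg b,\qquad \Pol(c)\subset N\Pol(b).
$$
\end{theorem}

We prove Theorem~\ref{thm:MV} in \S\ref{ss:MV}. Let $\partial_i$ be the quasi-derivations and ${}^*$ the anti-involution of $U_q(\lie n^+)$ used in~\cite{BG}, and let $\ell_i(b)$ be the largest $r\ge0$ with $\partial_i^r(b)\ne0$. For dominant weights $\lambda,\mu$, the highest weight vectors of weight $\nu$ in $V(\lambda)\otimes V(\mu)$ have a basis labeled by
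$$
\BB_{\lambda,\mu}^{\nu}=\{b\in\BB^{up}:\ \deg b=\lambda+\mu-\nu,\ \ \ell_i(b)\le(\alpha_i^\vee,\lambda),\ \ \ell_i(b^*)\le(\alpha_i^\vee,\mu)\ \text{ for all }i\}
$$
(see e.g.~\cite{BZ1}). Let $\omega_i$ be the fundamental weights. Put $\lambda_b=\sum_i\ell_i(b)\omega_i$ and $\tau(b)=(\lambda_b,\lambda_{b^*},\lambda_b+\lambda_{b^*}-\deg b)$.

\begin{corollary}\label{cor:tensor}
Let $\lie g$ be of finite type and let $N=N(\lie g)$.
\begin{enumerate}[\rm(a)]
\item If $\BB_{\lambda,\mu}^\nu\neq\emptyset$, then $\BB_{N\lambda,N\mu}^{N\nu}$ contains a cluster monomial.
\item If $V(N\nu)$ has multiplicity one in $V(N\lambda)\otimes V(N\mu)$, then any $b\in\BB_{\lambda,\mu}^\nu$ is a cluster monomial.
\item If $\lie g=\lie{sl}_n$ and the Littlewood--Richardson coefficient $c_{\lambda,\mu}^\nu$ equals $1$, then the only element of $\BB_{\lambda,\mu}^\nu$ is a cluster monomial.
\item The convex cone spanned by all $(\lambda,\mu,\nu)$ with $V(\nu)\subset V(\lambda)\otimes V(\mu)$ is generated by the triples $(\omega_i,0,\omega_i)$, $(0,\omega_i,\omega_i)$ and $\tau(x)$, where $x$ runs over finitely many cluster variables, frozen ones included.
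\end{enumerate}
\end{corollary}

Corollary~\ref{cor:tensor} is proved in \S\ref{ss:tensor}.

All of the above follows from one extremal principle, Theorem~\ref{thm:zero}. Cluster variables tropicalize to convex piecewise linear functions on the space of $g$-vectors. We show that if a positive combination of enough of these functions is non-negative, then its zero set is spanned by the $g$-vectors of part of a cluster. The proof deforms the function and follows its minimum, using induction on the rank at each step. The deformation is modeled on the proof of the Sarkisov program by Hacon and McKernan~\cite{HM}, although we use no birational geometry. Finding special points of a multiplicity polytope by optimization is an idea of Knutson and Tao~\cite{KT}.

The principle does not involve quantum groups, and we end with a topological application of it. Recall that the cluster complex has the mutable cluster variables as vertices and the subsets of clusters as faces.

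\begin{theorem}\label{thm:contr}
Let $B$ be a skew-symmetrizable matrix admitting a green-to-red sequence, and let $v\neq0$ be a real row vector with $vB=0$. Define the degree of a cluster variable to be the product of $v$ with its $g$-vector. Then the cluster variables of positive degree span a contractible subcomplex of the cluster complex.
\end{theorem}

This is an analogue of the contractibility of arc complexes of surfaces~\cite{Har,Hat,FST}. We prove it, in a stronger form, in \S\ref{ss:contr}. In \S\ref{ss:bi} we also give a counterexample to the conjecture of~\cite{BG} that bi-Schubert algebras have PBW bases.

\section{Tropical points and test functions}\label{sec:trop}

\subsection{Preliminaries}\label{ss:prelim}
Until \S\ref{ss:pf12} we work with commutative cluster algebras of geometric type. Let $J\subset\{1,\dots,m\}$ be the set of mutable indices; we call $|J|$ the rank. A seed $t$ consists of variables $\xx_t=(x_{t,1},\dots,x_{t,m})$ and an integer matrix $\tilde B_t$ with columns $\vv_{t,k}\in\ZZ^m$, $k\in J$. Its $J\times J$ submatrix is denoted by $B_t$. A cluster monomial is an element $\xx_t^{\mathbf u}$ with $\mathbf u\in\ZZ^m$ and $u_k\ge0$ for $k\in J$. Let $\ee_1,\dots,\ee_m$ be the standard basis of $\RR^m$. We make two assumptions.
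\begin{enumerate}[(A1)]
\item The seeds carry skew-symmetric integral bilinear forms $\Lambda_t$ which are compatible in the sense of~\cite{BZ2}:
\begin{equation}\label{eq:comp}
\Lambda_t(\vv_{t,k},\ee_j)=d_k\delta_{jk},\qquad d_k>0 .
\end{equation}
In particular, the columns of $\tilde B_t$ are linearly independent.
\item Some $B_t$ admits a green-to-red sequence; in the language of~\cite{Q1}, the seed $t$ is injective-reachable.
\end{enumerate}

For $k\in J$ define linear involutions $E^\pm$ of $\RR^m$ by $E^\pm\ee_k=-\ee_k+[\pm\vv_{t,k}]_+$ and $E^\pm\ee_j=\ee_j$ for $j\ne k$. Here $[\,\cdot\,]_+$ is the coordinatewise positive part. Thus
\begin{equation}\label{eq:E}
E^+\mathbf u-E^-\mathbf u=u_k\vv_{t,k}.
\end{equation}
Let $t'$ be the mutation of $t$ at $k$. By~\cite[\S3]{BZ2}, either of $E^\pm$ carries $\Lambda_t$ to $\Lambda_{t'}$ and the column space of $\tilde B_t$ onto that of $\tilde B_{t'}$.

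A \emph{tropical point} is a family $p=(p_t)$ of vectors in $\RR^m$ such that, for every mutation as above,
$$
p_{t'}=E^+p_t\ \text{ if }p_{t,k}\ge0,\qquad p_{t'}=E^-p_t\ \text{ if }p_{t,k}\le0 .
$$
Let $\TT$ be the set of tropical points. Each map $p\mapsto p_t$ is a bijection $\TT\to\RR^m$, called the chart $t$. Put
$$
C_t=\{p\in\TT: p_{t,k}\ge0\text{ for }k\in J\},\qquad \FF=\{p\in\TT:p_{t,k}=0\text{ for }k\in J\}.
$$
The vector space $\FF$ does not depend on $t$. A \emph{cluster cone} is a face of some $C_t$, so the smallest cluster cone is $\FF$. Let $\KK$ be the union of all cluster cones.

We need three known facts.
\begin{enumerate}[(F1)]
\item (\cite{FZ,GHKK}) For every cluster monomial $z$ and every seed $t$,
$$
z=\xx_t^{\gv_t(z)}F(\mathbf y),\qquad y_k=\xx_t^{\vv_{t,k}},
$$
where $F$ is a polynomial with non-negative coefficients and constant term $1$. The vectors $\gv_t(z)$ form a tropical point, and the points so obtained are exactly the integral points of $\KK$. In each chart the cluster cones form a rational fan. Modulo $\FF$, this fan is the cone over the cluster complex.
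\end{enumerate}
Replacing every $\tilde B_t$ by $-\tilde B_t$ does not change the cluster monomials. Hence we also have
\begin{equation}\label{eq:cog}
z=\xx_t^{\check\gv_t(z)}\check F(\mathbf y^{-1}),
\end{equation}
where $\check F$ is again a polynomial with non-negative coefficients and constant term $1$.
\begin{enumerate}[(F1)]
\setcounter{enumi}{1}
\item (\cite{Mul,Q1,Q3,Q4}) Property (A2) holds for every seed if it holds for one. It is preserved by a change of sign and by passing to principal submatrices. In particular, for every $t$ and $k\in J$ there are cluster variables $x'$ and $x''$ such that $\gv_t(x')\equiv\check\gv_t(x'')\equiv-\ee_k$ modulo the span of the $\ee_j$, $j\notin J$.
\item (\cite{Q4,Q5}; see also~\cite{CL}) Fix $t$ and $k\in J$. Freeze $k$, that is, delete the column $\vv_{t,k}$. If $z$ is a cluster monomial, then $\xx_t^{\gv_t(z)}F|_{y_k=0}(\mathbf y)$ is a cluster monomial of the resulting cluster algebra.
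\end{enumerate}
We will apply (F3) to $-\tilde B_t$, that is, to the expansion~\eqref{eq:cog}. Note that (A1) and (A2) survive freezing.

\subsection{Tropicalized cluster variables}
A \emph{grading} is a function $\ell:\TT\to\RR$ which, in the chart $t$, is linear and vanishes on the columns of $\tilde B_t$. By~\eqref{eq:E} this notion is independent of $t$. Let $\LL$ be the vector space of gradings.

For a product $z$ of cluster monomials, possibly from different seeds, set
$$
h_z(p)=\max\{\Lambda_t(\mathbf u,p_t):\ \xx_t^{\mathbf u}\text{ occurs in the Laurent expansion of }z\}.
$$
Up to conventions this is the tropical invariant of Cao~\cite{Cao}. We include the short proof of its basic properties.

\begin{lemma}\label{lem:h}
\begin{enumerate}[\rm(a)]
\item The function $h_z$ does not depend on $t$, and $h_{zz'}=h_z+h_{z'}$. In every chart $h_z$ is the maximum of finitely many linear functions.
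\item The function $h_z$ is linear on every $C_t$.
\item If $x=x_{t,j}$, then $h_x$ is linear in the chart $t$ and takes the value $-d_k\delta_{jk}$ on $\vv_{t,k}$. In particular, $h_x\in\LL$ if $x$ is frozen.
\end{enumerate}
\end{lemma}

\begin{proof}
By positivity, $h_z(p)$ is the value of $z$ in the semifield $(\RR,\max,+)$ when each $x_{t,j}$ is given the value $\xi_{t,j}=\Lambda_t(\ee_j,p_t)$. So for (a) it suffices to check that these values obey the tropical exchange relations. Let $t'$ be the mutation of $t$ at $k$, and choose the sign so that $\pm p_{t,k}\ge0$. Then $\xi_{t',j}=\Lambda_t(E^\pm\ee_j,p_t)$. This equals $\xi_{t,j}$ for $j\neq k$, while
$$
\xi_{t,k}+\xi_{t',k}=\Lambda_t([\pm\vv_{t,k}]_+,p_t).
$$
By~\eqref{eq:comp} we have $\Lambda_t([\vv_{t,k}]_+,p_t)-\Lambda_t([-\vv_{t,k}]_+,p_t)=d_kp_{t,k}$. Hence the chosen sign gives the larger of the two possible values, as required.

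By~\eqref{eq:comp} and~\eqref{eq:cog},
\begin{equation}\label{eq:h}
h_z(p)=\Lambda_t(\check\gv_t(z),p_t)+\max_{\mathbf u}\Big(-\sum_{k\in J}d_ku_kp_{t,k}\Big),
\end{equation}
where $\mathbf u\in\ZZ_{\ge0}^J$ runs over the exponents of $\check F$. On $C_t$ the maximum is attained at $\mathbf u=0$, which proves (b). Part (c) is~\eqref{eq:comp}.
\end{proof}

\subsection{Test functions}
For a finite set $S$ of mutable cluster variables define
$$
\Psi_S:\TT\to\RR^S\times\LL^*,\qquad \Psi_S(p)=\big((h_x(p))_{x\in S},\ \ell\mapsto\ell(p)\big).
$$
Write $p'\le_Sp$ if $\Psi_S(p)-\Psi_S(p')\in\RR_{\ge0}^S\times\{0\}$. Call $S$ \emph{separating} if $\Psi_S$ is injective. For $S=\{x_{t,k}:k\in J\}$, Lemma~\ref{lem:h}(c) gives
\begin{equation}\label{eq:dom}
p'\le_Sp\iff p'_t-p_t\in\tilde B_t\,\RR_{\ge0}^J .
\end{equation}
Consequently, a set containing all mutable variables of some seed is separating.

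\begin{definition}
A \emph{test function with support $S$} is a function of the form
$$
\varphi=\ell+\sum_{x\in S}r_xh_x,\qquad \ell\in\LL,\quad r_x>0 .
$$
It is \emph{regular} if it can be written in this way with a separating $S$.
\end{definition}

A test function is homogeneous, convex and piecewise linear in every chart, and it is linear on cluster cones. If it is non-negative, then it vanishes on $\FF$. We denote the zero set of $\varphi$ by $Z(\varphi)$.

\begin{lemma}\label{lem:phit}
For every seed $t$ there is a test function $\varphi_t\ge0$ which vanishes on $C_t$ and whose support $S_t$ contains all $x_{t,k}$, $k\in J$. In particular, $\varphi_t$ is regular.
\end{lemma}

\begin{proof}
Multiply all $x_{t,k}$, $k\in J$, and the corresponding variables $x''$ from (F2). After multiplying by a Laurent monomial in frozen variables we obtain a product $z$ with $\check\gv_t(z)=0$. By~\eqref{eq:h} we can take $\varphi_t=h_z$.
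\end{proof}

\section{Zero sets of test functions}\label{sec:zero}

This section is devoted to the following extremal principle.

\begin{theorem}\label{thm:zero}
Assume {\rm(A1)} and {\rm(A2)}. Then the zero set of any non-negative regular test function is a cluster cone.
\end{theorem}

The proof is by induction on the rank. In rank zero $\TT=\FF$ and the assertion is trivial. For the rest of the section we assume the theorem for all smaller ranks.

\subsection{Zero sets which meet a cluster cone}
We first use the fact that a test function is convex in two different charts.

\begin{lemma}\label{lem:sign}
Let $\varphi\ge0$ be a regular test function and let $p,p'\in Z(\varphi)$. Then $p_{t,k}\,p'_{t,k}\ge0$ for every seed $t$ and every $k\in J$.
\end{lemma}

\begin{proof}
Suppose not. After rescaling, we may assume that $p_{t,k}=1$ and $p'_{t,k}=-1$. Let $t'$ be the mutation of $t$ at $k$. Let $\sigma$ and $\sigma'$ be the sums of $p$ and $p'$ computed in the charts $t$ and $t'$, respectively. Since $\sigma_{t,k}=0$, formula~\eqref{eq:E} gives
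$$
\sigma'_{t'}-\sigma_{t'}=(E^+p_t+E^-p'_t)-E^-(p_t+p'_t)=\vv_{t,k}\neq0 .
$$

Let $S$ be a separating support of $\varphi$. By Lemma~\ref{lem:h}(a) we have $h_x(\sigma)\le h_x(p)+h_x(p')$ for all $x\in S$, while gradings are additive. If one of these inequalities were strict, we would get $\varphi(\sigma)<\varphi(p)+\varphi(p')=0$. Therefore $\Psi_S(\sigma)=\Psi_S(p)+\Psi_S(p')$. The same holds for $\sigma'$. Hence $\sigma=\sigma'$, a contradiction.
\end{proof}

The next step is the only one which uses the induction hypothesis.

\begin{proposition}\label{prop:local}
Let $\varphi\ge0$ be a regular test function. If $Z(\varphi)$ meets $\KK\setminus\FF$, then $Z(\varphi)$ is a cluster cone.
\end{proposition}

\begin{proof}
Suppose that $Z(\varphi)$ meets $C_t\setminus\FF$. We work in the chart $t$. Since $\varphi$ is linear and non-negative on $C_t$, there is $k\in J$ with $\varphi(\ee_k)=0$.

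Freeze $k$. The seeds of the new cluster algebra are the seeds $t'$ obtained from $t$ by mutations in $J\setminus\{k\}$. The transition maps between their charts are the same as before, and they commute with translation by $\ee_k$. So the new space of tropical points is identified with $\TT$, and its cluster cones are the faces of the cones $C_{t'}+\RR\ee_k$. Every old grading is also a new one.

For a test function $\psi$ put
$$
\psi'(p)=\psi(s\ee_k+p)-s\psi(\ee_k),\qquad s\gg0 .
$$
For a cluster variable $x$, the function $h'_x$ is given by~\eqref{eq:h} with the maximum restricted to exponents satisfying $u_k=0$. By (F3), this means that $h'_x=h_{z(x)}$ for a cluster monomial $z(x)$ of the new algebra.

Let $S$ be a separating support of $\varphi$. Let $S'$ be the set of mutable variables of the new algebra that occur in the $z(x)$, $x\in S$. Then $\varphi'$ is a non-negative test function of the new algebra with support $S'$. We claim that $S'$ is separating. Indeed, let $\Psi_{S'}(p)=\Psi_{S'}(\tilde p)$. Then $h'_x(p)=h'_x(\tilde p)$ for all $x\in S$, and all old gradings agree on $p$ and $\tilde p$. Hence $\Psi_S(s\ee_k+p)=\Psi_S(s\ee_k+\tilde p)$ for $s\gg0$, and so $p=\tilde p$.

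By the induction hypothesis, $Z(\varphi')$ is a face of $C_{t'}+\RR\ee_k$ for some $t'$ as above. Since $\varphi$ is subadditive and $\varphi(\ee_k)=0$, we have $0\le\varphi'\le\varphi$. Since $\varphi$ is linear on $C_{t'}$, which contains $\ee_k$, we have $\varphi'=\varphi$ on $C_{t'}$. Thus
$$
Z(\varphi')\cap C_{t'}\subset Z(\varphi)\subset Z(\varphi')\subset C_{t'}+\RR\ee_k .
$$
Finally, $\ee_k\in Z(\varphi)$, so Lemma~\ref{lem:sign} shows that $p_{t',k}\ge0$ for all $p\in Z(\varphi)$. Therefore $Z(\varphi)=Z(\varphi')\cap C_{t'}$, which is a face of $C_{t'}$.
\end{proof}

\subsection{A constraint which excludes $\FF$}
Proposition~\ref{prop:local} gives no information at points of $\FF$. We will keep away from them by means of the following lemma.

\begin{lemma}\label{lem:psi}
Let $\varphi\ge0$ be a regular test function and let $p\in Z(\varphi)\setminus\FF$. Then there are a test function $\psi$ and a point $c\in\KK$ such that
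$$
\psi|_\FF=0,\qquad \psi(p)<0,\qquad \psi(c)<0 .
$$
\end{lemma}

\begin{proof}
By (F2), in every chart $\KK$ contains all vectors $\pm\ee_k$, $k\in J$. Hence
\begin{itemize}
\item[$(*)$] a non-zero function which is linear in some chart and vanishes on $\FF$ takes both signs on $\KK$.
\end{itemize}

Let $S$ be a separating support of $\varphi$. The set $\Psi_S(\FF)$ is a linear subspace by Lemma~\ref{lem:h}(b), and it does not contain $\Psi_S(p)$. Choose a linear form $\xi$ which vanishes on $\Psi_S(\FF)$ and is negative at $\Psi_S(p)$. For small $\varepsilon>0$, the function $\psi_0=\varphi+\varepsilon\,\xi\circ\Psi_S$ is a test function with support $S$. It vanishes on $\FF$, and $\psi_0(p)<0$. Fix a seed $t$.

Suppose that $B_t$ is singular. Then $\FF$ and the columns of $\tilde B_t$ do not span $\RR^m$, so some non-zero grading $\ell$ vanishes on $\FF$. Changing its sign, we may assume that $\ell(p)\le0$. By $(*)$ there is $c\in\KK$ with $\ell(c)<0$. Take $\psi=\psi_0+r\ell$ with $r\gg0$.

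Suppose that $B_t$ is invertible. Then restriction is an isomorphism $\LL\to\FF^*$. So for each $x\in S$ there is a unique $h_x^\circ\in h_x+\LL$ vanishing on $\FF$, and $\psi_0$ is a positive combination of the $h^\circ_x$. Hence $h_x^\circ(p)<0$ for some $x$. Take $\psi=h_x^\circ$. This function is linear in the chart of any seed containing $x$, so $c$ exists by $(*)$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:zero}}
Let $\varphi\ge0$ be a regular test function. If $Z(\varphi)=\FF$, we are done. Otherwise pick $p\in Z(\varphi)\setminus\FF$, and choose $\psi$ and $c$ as in Lemma~\ref{lem:psi}. Let $c\in C_t$; we work in the chart $t$. After rescaling, $p$ and $c$ lie in the convex polyhedron
$$
P=\{\psi\le-1\},
$$
which is disjoint from $\FF$. With $\varphi_t$ as in Lemma~\ref{lem:phit}, put
$$
f_s=(1-s)\varphi_t+s\varphi\ge0,\qquad 0\le s\le1 .
$$

Subdivide $P$ into finitely many polyhedra which contain no lines and on which both $\varphi_t$ and $\varphi$ are linear. Let $V$ be the finite set of their vertices. Since $f_s$ is bounded below, it attains its minimum $\kappa(s)\ge0$ over $P$ at a point of $V$. Let $V_s\neq\emptyset$ be the set of all such points of $V$. By continuity,
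\begin{equation}\label{eq:usc}
V_{s'}\subset V_s\quad\text{for all $s'$ sufficiently close to $s$.}
\end{equation}

Consider the regular test function
$$
\tilde f_s=f_s+\kappa(s)\psi .
$$
It is non-negative. This is clear where $\psi\ge0$, and a point with $\psi<0$ can be rescaled so that $\psi=-1$, in which case $f_s\ge\kappa(s)$. On $V_s$ we have $\tilde f_s\le\kappa(s)-\kappa(s)=0$. Thus $V_s\subset Z(\tilde f_s)\setminus\FF$. By Proposition~\ref{prop:local}, the following conditions on $s$ are equivalent:
$$
V_s\cap\KK\ne\emptyset;\qquad Z(\tilde f_s)\text{ is a cluster cone};\qquad V_s\subset\KK .
$$
By~\eqref{eq:usc}, the first condition defines a closed subset of $[0,1]$ and the last one an open subset. So they hold either for all $s$ or for none.

Since $\varphi_t(c)=0$, we have $\kappa(0)=0$ and $c\in Z(\tilde f_0)$. By Proposition~\ref{prop:local} the conditions hold for $s=0$, hence also for $s=1$. Since $\varphi(p)=0$, we have $\kappa(1)=0$ and $\tilde f_1=\varphi$. Therefore $Z(\varphi)$ is a cluster cone.\qed

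\section{Proofs of main results}

\subsection{A retraction onto cluster cones}
We keep the assumptions (A1) and (A2). Call a finite set $S$ of mutable cluster variables \emph{large} if it contains $S_t$ for some seed $t$. A large set is separating, so $\le_S$ is a partial order on $\TT$. Let $\KK_S$ be the set of its minimal elements. Clearly $\KK_S\subset\KK_{S'}$ if $S\subset S'$.

\begin{theorem}\label{thm:retract}
Let $S$ be large.
\begin{enumerate}[\rm(a)]
\item The set $\KK_S$ is a union of finitely many cluster cones. It contains $C_t$ whenever $S_t\subset S$.
\item For each $p\in\TT$ the set $D(p)=\{p':p'\le_Sp\}$ is a compact convex polytope in every chart.
\item There is a continuous retraction $\rho:\TT\to\KK_S$ such that $\rho(p)\le_Sp$ for all $p$.
\end{enumerate}
\end{theorem}

\begin{proof}
(a) By Lemma~\ref{lem:h}(a), the set $\mathcal E=\Psi_S(\TT)+\RR_{\ge0}^S\times\{0\}$ is a linear image of a convex polyhedral cone. So it is itself such a cone.

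Let $p\in\KK_S$. The closed convex cone $\mathcal E+\RR\Psi_S(p)$ does not meet the simplex spanned by the negatives of the basis vectors of $\RR^S$. Indeed, if it contained a point $-\mathbf u$ of that simplex, then $\Psi_S(p)-\varepsilon\mathbf u$ would lie in $\mathcal E$ for small $\varepsilon>0$, contrary to minimality. Hence some linear form $\xi$ is non-negative on $\mathcal E$, zero at $\Psi_S(p)$, and positive on all basis vectors of $\RR^S$. Then $\varphi=\xi\circ\Psi_S$ is a non-negative test function with support $S$ which vanishes at $p$.

Conversely, let $\varphi\ge0$ be a test function with support $S$. If $p'\le_Sp$ and $p'\neq p$, then $\varphi(p')<\varphi(p)$. Hence $Z(\varphi)\subset\KK_S$.

So $\KK_S$ is the union of the sets $Z(\varphi)$ for such $\varphi$. They are cluster cones by Theorem~\ref{thm:zero}. There are finitely many of them, because each is the preimage of a face of $\mathcal E$. Finally, if $S_t\subset S$, then $C_t\subset Z(\varphi_t)\subset\KK_{S_t}\subset\KK_S$.

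(b) In any chart, $D(p)$ is given by a system $A\mathbf u\le\beta(p)$. Here $A$ is an integer matrix independent of $p$, and $\beta$ is continuous and takes integer values at integral points. Let $S_t\subset S$ and $p'\in D(p)$. The $h_x(p')$, $x\in S_t$, are bounded above and $\varphi_t(p')\ge0$, so they are also bounded below. The $h_{x_{t,k}}$ and the gradings span all linear functions in the chart $t$. Hence $D(p)$ is bounded.

(c) Let $\rho(p)$ be a point of $D(p)$ at which $\sum_{x\in S}\exp h_x$ is minimal. If two points of $D(p)$ have different images under $\Psi_S$, then the value at their midpoint is less than the average of their values. So $\rho(p)$ is unique. It is clearly minimal for $\le_S$, and $\rho(p)=p$ for $p\in\KK_S$. The non-empty polytope $\{A\mathbf u\le\beta(p)\}$ depends continuously on $p$ in the Hausdorff metric~\cite{Hof}. Therefore so does the unique minimizer $\rho(p)$.
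\end{proof}

\subsection{Proofs of Theorems~\ref{thm:exist} and~\ref{thm:char}}\label{ss:pf12}
We use the following results of~\cite{GLS,GY} and~\cite[Theorems~9.5.1 and~9.5.2]{Q2}. The algebra $U_q(w)$ is a quantum cluster algebra, with frozen variables not inverted, and its seeds satisfy (A1) and (A2). The basis $\BB[w]$ is the common triangular basis of its localization. In particular:
\begin{itemize}
\item in each seed $t$, the Laurent expansion of $b\in\BB[w]$ has a monomial with coefficient $1$ whose exponent $\gv_t(b)$ dominates all other exponents;
\item the map $b\mapsto\gv(b)=(\gv_t(b))_t$ is a bijection from $\BB[w]$ onto the set of integral tropical points;
\item $\BB[w]$ contains all quantum cluster monomials.
\end{itemize}
Quantum and commutative cluster monomials have the same $g$-vectors. Hence
\begin{equation}\label{eq:inK}
b\text{ is a cluster monomial}\iff\gv(b)\in\KK\iff b^{[N]}\text{ is a cluster monomial}.
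\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:exist}]
Let $S$ be a large set containing the mutable variables of all seeds from $\mathcal S$. By Theorem~\ref{thm:retract}(a) there is a finite set of seeds $\mathcal S'$ such that $\KK_S\subset\bigcup_{t'\in\mathcal S'}C_{t'}$.

Let $p=\gv(b)$. By Theorem~\ref{thm:retract}(b),(c), the polytope $D(p)\cap C_{t'}$ is non-empty for some $t'\in\mathcal S'$. Let $p'$ be one of its vertices. The polytope is defined by integer inequalities whose left-hand sides depend only on $S$ and $t'$. By Cramer's rule, $N_1p'$ is integral for some $N_1\ge1$ independent of $b$.

For $t\in\mathcal S$ we have $N_1(p'_t-p_t)=\tilde B_t\mathbf u_t$ with $\mathbf u_t\in\RR_{\ge0}^J$, by~\eqref{eq:dom}. The columns of $\tilde B_t$ are independent, so all $N_2\mathbf u_t$ are integral for some $N_2\ge1$ depending only on $\mathcal S$. Take $N=N_1N_2$, and let $c$ be the cluster monomial of $t'$ with $\gv(c)=Np'$.
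\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:char}]
Suppose that $b$ is isolated, and apply Theorem~\ref{thm:exist} to the corresponding set $\mathcal S$. The resulting cluster monomial must equal $b^{[N]}$. By~\eqref{eq:inK}, $b$ is a cluster monomial.

Conversely, let $\gv(b)\in C_t$. Choose a finite set of seeds $\mathcal S$, containing $t$, such that every variable from $S_t$ belongs to one of them. If $b'\preceq_{t'}b^{[N]}$ for all $t'\in\mathcal S$, then $\gv(b')\le_{S_t}N\gv(b)$ by~\eqref{eq:dom}. But $N\gv(b)\in C_t\subset\KK_{S_t}$, so $b'=b^{[N]}$.
\end{proof}

\subsection{Lusztig data and proof of Theorem~\ref{thm:MV}}\label{ss:MV}
Let $\lie g$ be of finite type, with Cartan matrix $(a_{ij})$, and let $w=w_\circ$. Each $\ii\in R(w_\circ)$ gives a seed $t_\ii$, and all these seeds are related by mutations. We recall their description (see~\cite{BFZ,GLS,GY,Q2}).

Let $k^+$ be the least $l>k$ with $i_l=i_k$. The index $k$ is mutable if and only if $k^+$ exists. The $g$-vector of $b_{\ii,\mathbf a}$ in the seed $t_\ii$ has coordinates $a_k-a_{k^+}$, where $a_{k^+}=0$ if $k$ is frozen. Under this linear isomorphism the $k$th column of $\tilde B_{t_\ii}$ corresponds to $-\mathbf n_k$, where
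\begin{equation}\label{eq:n}
\mathbf n_k=\ee_k+\ee_{k^+}+\sum_{k<l<k^+}a_{i_li_k}\ee_l .
\end{equation}
Thus $b_{\ii,\mathbf a'}\preceq_{t_\ii}b_{\ii,\mathbf a}$ if and only if $\mathbf a-\mathbf a'\in\sum_k\ZZ_{\ge0}\mathbf n_k$.

Theorem~\ref{thm:exist} only provides an element of the localized basis. The following standard argument controls its frozen exponents.

\begin{lemma}\label{lem:opt}
There is a finite set of seeds $\mathcal S_0$ with the following property. If $b\in\BB^{up}$ and $c$ is a cluster monomial with $c\preceq_tb$ for all $t\in\mathcal S_0$, then $c\in\BB^{up}$.
\end{lemma}

\begin{proof}
Fix a frozen variable $x$. For a suitable $\ii\in R(w_\circ)$ it has index $m$ in the seed $t_\ii$. By~\eqref{eq:n}, the corresponding row of $-\tilde B_{t_\ii}$ is zero or a row of the identity matrix. Apply a green-to-red sequence for $-B_{t_\ii}$. By definition, it turns the frozen rows that were rows of the identity matrix into non-positive rows. So we reach a seed $t(x)$ in which the row of $x$ in $\tilde B_{t(x)}$ is non-negative. Let $\mathcal S_0$ consist of the seeds $t(x)$.

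Laurent expansions of elements of $U_q(\lie n^+)$ are polynomial in the frozen variables, so the $x$-coordinate of $\gv_{t(x)}(b)$ is non-negative. Every exponent in the expansion of $c$ in the seed $t(x)$ is obtained from $\gv_{t(x)}(b)$ by adding columns of $\tilde B_{t(x)}$. Hence the $x$-adic valuation of $c$ at $q=1$ is non-negative. This valuation does not depend on the seed, because no exchange binomial is divisible by $x$. In the seed of $c$ it is simply the exponent of $x$. Therefore $c\in U_q(\lie n^+)\cap\BB[w_\circ]=\BB^{up}$.
\end{proof}

Apply Theorem~\ref{thm:exist} to $\mathcal S=\mathcal S_0\cup\{t_\ii:\ii\in R(w_\circ)\}$, and let $N(\lie g)=N$ be the resulting integer. Given $b\in\BB^{up}$, we obtain a cluster monomial $c$, which lies in $\BB^{up}$ by Lemma~\ref{lem:opt}. For each $\ii$, write $b=b_{\ii,\mathbf a}$ and $c=b_{\ii,\mathbf a'}$. Then
\begin{equation}\label{eq:a'}
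\mathbf a'=N\mathbf a-\sum_ku_k\mathbf n_k,\qquad u_k\ge0 .
\end{equation}

Put $w_r=s_{i_1}\cdots s_{i_r}$. We have $w_l(\alpha_{i_k})=w_{l-1}(\alpha_{i_k})-a_{i_li_k}\alpha_\ii^{(l)}$. As in~\cite[\S5.2]{BG}, the following sum therefore telescopes:
$$
\sum_{l\le r}(\mathbf n_k)_l\,\alpha_\ii^{(l)}=
\begin{cases}-w_r(\alpha_{i_k}),&k\le r<k^+,\\0,&\text{otherwise.}\end{cases}
$$
Let $Q^+_\RR$ be the cone spanned by the simple roots. By~\eqref{eq:a'} we get $\deg c=N\deg b$ and $\mu_{\ii,r}(c)\in N\mu_{\ii,r}(b)+w_rQ^+_\RR$ for all $\ii$ and $r$. By~\cite{Kam}, every $b'\in\BB^{up}$ satisfies
$$
\Pol(b')=\bigcap_{\ii,r}\big(\mu_{\ii,r}(b')+w_rQ_\RR^+\big).
$$
Hence $\Pol(c)\subset N\Pol(b)$.\qed

\subsection{Tensor products and proof of Corollary~\ref{cor:tensor}}\label{ss:tensor}
Let $b=b_{\ii,\mathbf a}$. It is well known that $\ell_i(b^*)=a_1$ if $\alpha_\ii^{(1)}=\alpha_i$, and $\ell_i(b)=a_m$ if $\alpha_\ii^{(m)}=\alpha_i$ (see~\cite{BZ1} and~\cite[\S4.3]{BG}). For each $i$, both situations occur for suitable $\ii$. The first and last coordinates of every $\mathbf n_k$ are non-negative. So by~\eqref{eq:a'}, the cluster monomial $c$ constructed above satisfies
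$$
\ell_i(c)\le N\ell_i(b)=\ell_i(b^{[N]}),\qquad \ell_i(c^*)\le N\ell_i(b^*)=\ell_i\big((b^{[N]})^*\big).
$$
Thus $b\in\BB_{\lambda,\mu}^\nu$ implies that both $c$ and $b^{[N]}$ belong to $\BB_{N\lambda,N\mu}^{N\nu}$. This proves (a).

Under the hypothesis of (b) we get $b^{[N]}=c$, and~\eqref{eq:inK} applies. Part (c) follows from (b) and from Fulton's conjecture, proved in~\cite{KTW}: if $c_{\lambda,\mu}^\nu=1$, then $c_{N\lambda,N\mu}^{N\nu}=1$ for all $N\ge1$.

All the triples listed in (d) lie in the cone. Conversely, if $c\in\BB_{N\lambda,N\mu}^{N\nu}$, then $N(\lambda,\mu,\nu)-\tau(c)$ is a non-negative combination of the $(\omega_i,0,\omega_i)$ and $(0,\omega_i,\omega_i)$. By the Leibniz rule, $\ell_i$ is additive on products. So $\tau(c)$ is a sum of triples $\tau(x)$, where $x$ belongs to one of the finitely many seeds of Theorem~\ref{thm:MV}.\qed

\subsection{Contractibility and proof of Theorem~\ref{thm:contr}}\label{ss:contr}
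We return to an arbitrary cluster algebra satisfying (A1) and (A2). Give $\KK$ the weak topology determined by its cones.

\begin{theorem}\label{thm:poly}
Let $\psi_1,\dots,\psi_r$ be test functions and let $c_1,\dots,c_r\in\RR$. If the set
$$
P=\{p\in\TT:\psi_j(p)\le c_j\text{ for all }j\}
$$
is non-empty, then $P\cap\KK$ is non-empty and contractible.
\end{theorem}

\begin{proof}
Let $S$ be a large set containing the supports of all $\psi_j$. If $p\in P$ and $p'\le_Sp$, then $p'\in P$. So the map $\rho$ of Theorem~\ref{thm:retract} retracts $P$ onto $P\cap\KK_S$. Since $P$ is convex in any chart, $P\cap\KK_S$ is non-empty and contractible.

A compact subset of the polyhedral complex $P\cap\KK$ lies in finitely many cones $C_t$, hence in some $\KK_S$ as above. Therefore $P\cap\KK$ is connected and all its homotopy groups vanish. By Whitehead's theorem it is contractible.
\end{proof}

To prove Theorem~\ref{thm:contr}, take principal coefficients, for which (A1) holds by~\cite{BZ2}. Extended by zero on the frozen coordinates, $v$ defines a non-zero grading $\ell$ which vanishes on $\FF$. Apply Theorem~\ref{thm:poly} to the test function $-\ell$. It shows that $\{\ell\ge1\}\cap\KK$ is contractible. After dividing by $\FF$ and projecting radially, we see that the part of the cluster complex on which $\ell>0$ is contractible. Shrinking the barycentric coordinates of all vertices of degree $\le0$ to zero gives a deformation retraction of this part onto the subcomplex in question.\qed

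\section{Examples}

\subsection{An element which is not isolated}
Let $\lie g=\widehat{\lie{sl}}_2$, $w=s_1s_2s_1s_2$ and $\ii=(1,2,1,2)$. Write $b_{\mathbf a}$ for $b_{\ii,\mathbf a}$. The frozen variables are $b_{(1,0,1,0)}$ and $b_{(0,1,0,1)}$, and the vectors~\eqref{eq:n} are $\mathbf n_1=(1,-2,1,0)$ and $\mathbf n_2=(0,1,-2,1)$. The element $b=b_{(1,0,0,1)}$ satisfies the Chebyshev relation
$$
b^2=b^{[2]}+b_{(1,1,1,1)}
$$
(see~\cite{Lam}, where the normalization is different). Hence $b_{(1,1,1,1)}\preceq_tb^{[2]}$ in every seed. In the seed $t_\ii$ this is the identity $(2,0,0,2)-\mathbf n_1-\mathbf n_2=(1,1,1,1)$. So $b$ is not isolated. The element below $b^{[2]}$ is a cluster monomial, namely the normalized product of the two frozen variables.

\subsection{Bi-Schubert algebras}\label{ss:bi}
The bi-Schubert algebra $U_q(w,w')=U_q(w)\cap U_q(w')^*$ has the basis $\BB(w,w')=\BB(w)\cap\BB(w')^*$ by~\cite{BG}. Let $\lie g$ be of finite type. Choosing $\ii\in R(w_\circ)$ which begins with a reduced word for $w$, we see that $b\in\BB(w)$ if and only if $\Pol(b)\subset\deg b+wQ^+_\RR$. Also $\Pol(b^*)=\deg b-\Pol(b)$ by~\cite{Kam}. So if $b\in\BB(w,w')$, then the cluster monomial $c$ of Theorem~\ref{thm:MV} belongs to $\BB(w,w')$ as well. In particular, if $\gamma$ is a degree occurring in $U_q(w,w')$, then this algebra contains a cluster monomial of degree $N\gamma$.

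It is conjectured at the end of~\cite[\S1]{BG} that every bi-Schubert algebra has a basis of ordered monomials. This is not the case.

\begin{proposition}
Let $\lie g=\lie{sl}_5$ and $w=s_2w_\circ$. Then $U_q(w,w)$ has no basis consisting of all ordered monomials in a family of homogeneous elements.
\end{proposition}

\begin{proof}
We have $U_q(w)=\ker\partial_2$. By~\cite[\S3]{BG}, this algebra is a direct sum of finite-dimensional $U_q(\lie{sl}_2)$-modules, in which the raising operator has degree $\alpha_2$, and $U_q(w,w)$ is the space of lowest weight vectors. So the Hilbert series of $U_q(w,w)$ is determined by that of $U_q(w)$.

The latter is the Hilbert series of the symmetric algebra on the nine positive roots other than $\alpha_2$. These roots form three doublets for $\lie{sl}_2$, with lowest degrees $\alpha_1$, $\alpha_3$, $\alpha_3+\alpha_4$, and three singlets. The lowest weight vectors of this symmetric algebra are generated by the singlets, the lowest vectors $u_1,u_2,u_3$ of the doublets, and the three determinants $\Delta_{jk}$ of pairs of doublets. The only relation is
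$$
u_1\Delta_{23}-u_2\Delta_{13}+u_3\Delta_{12}=0,
$$
of degree $\gamma=\alpha_1+\alpha_2+2\alpha_3+\alpha_4$. Hence the Hilbert series of $U_q(w,w)$ is $(1-e^\gamma)\prod_\beta(1-e^\beta)^{-1}$, where $\beta$ runs over the degrees of the nine generators. Eight of these degrees are roots and the remaining one is $\alpha_2+2\alpha_3+\alpha_4$, so none of them equals $\gamma$.

The exponents in an expansion $\prod_\beta(1-e^\beta)^{-n_\beta}$ are unique. Here $n_\gamma=-1$, whereas a basis of ordered monomials would force $n_\gamma\ge0$.
\end{proof}

\end{document}
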